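\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[round]{natbib}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{Dynamic Quantile Regression in Short Panels\\ with Unrestricted Feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a panel quantile regression in which the intercept, the slopes, and the loading on an individual effect are unknown functions of the quantile index. The regressors may include lagged outcomes and may respond to the entire past and to the individual effect in an unrestricted way. We prove that, under tail and support conditions, four periods point identify this model whenever they identify its mean slope. The Arellano--Bond rank condition therefore identifies every quantile coefficient, the distribution of the effect, and the feedback process. No completeness or Markov feedback assumption is used. Two periods are not enough, and three are enough under one more finite-dimensional rank condition. The argument extends to interactive effects, to heterogeneity that evolves over time, and to nonparametric regressor effects. It yields a fixed-$T$ estimator built from one instrumental-variables regression and a sequence of least-squares problems. The estimator is $\sqrt n$-asymptotically normal for spline coefficients. For bounded nonparametric coefficients it converges at the rate $\log\log n/\log n$, which is minimax up to the factor $\log\log n$.
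\end{abstract}

\noindent\textbf{Keywords:} panel data; quantile regression; feedback; fixed effects; point identification.

\noindent\textbf{JEL classification:} C13, C14, C23.

\section{Introduction}

Linear mean regression can handle individual effects and dynamics together in a short panel. One differences out the effect and uses the past as an instrument \citep{ah1981,ab1991}. Nothing has to be assumed about initial conditions or about how the regressors react to earlier outcomes. Quantile regression has lacked a counterpart. Its fixed-effects estimators, static or dynamic, are justified by letting the number of periods grow \citep{koenker2004,galvao2011,gk2016,ahw2026,cw2026}. For fixed $T$, \citet{kt2026a} show that the usual remedy of stationary residuals forces the slopes to be the same at all quantiles. \citet{kt2026b} drop stationarity and restrict one or two quantiles. They obtain sharp identified sets under strict exogeneity and outer bounds for predetermined regressors.

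This paper shows that the full quantile process is point identified with predetermined regressors. Omit the individual subscript and let $H_t=(X_1,Y_1,\ldots,X_{t-1},Y_{t-1},X_t)$ be the history observed just before $Y_t$. The model is
\begin{equation}
Q_\tau(Y_t\mid H_t,A)=c(\tau)+X_t'\beta(\tau)+\rho(\tau)A,
\qquad \tau\in(0,1),\quad t=1,\ldots,T.
\label{eq:model}
\end{equation}
The right-hand side is the specification from which \citet{kt2026a} start. We condition on the past, where they condition on the whole regressor path. The vector $X_t\in\R^p$ may contain lagged outcomes, in which case $X_1$ contains the initial condition. The dependence between $A$ and $X_1$ is unspecified. So is the feedback process, that is, the law of $X_{t+1}$ given $(H_t,Y_t,A)$, which may change from period to period.

The main contribution is Theorem \ref{thm:main}. With $T\geq4$, the functions $(c,\beta,\rho)$ and the joint law of $A$ and the data are identified if and only if the mean slope $\bar\beta=\int_0^1\beta(\tau)\,d\tau$ is identified. An infinite-dimensional latent-variable problem thus reduces to a linear instrumental-variables problem. The proof is a doubling argument. If the first $K$ conditional moments of the outcome are known, each period supplies unbiased proxies for $A,\ldots,A^K$. Products over four periods then supply proxies for powers up to $A^{4K}$, and feedback does not bias these products. That is exactly what is needed to compute the least-squares regression of $Y_1^{2K}$ on polynomials in $(X_1,A)$ without observing $A$. So $K$ moments deliver $2K$ moments, and the same four periods can be used again.

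The second contribution is to map the scope of this result. The rank condition cannot be weakened to within-individual variation of the regressors, however long the panel. Two periods do not identify the model, and three do under a rank condition on second moments. Given the conditional mean, $d+3$ periods suffice with $d$ interactive effects, and five suffice when the effect follows its own quantile autoregression.

The third contribution is a fixed-$T$ estimator that estimates neither the individual effects nor their distribution nor the feedback process. It is $\sqrt n$-asymptotically normal when the coefficient functions are linear splines. For nonparametric coefficient functions we determine the minimax rate up to an iterated logarithm.

The closest identification result is that of \citet{abon2016}. They allow an outcome equation that is nonlinear in the effect, and they identify it through the spectral arguments of \citet{hs2008} and \citet{hshum2012}. That route assumes injectivity of integral operators and a Markov feedback process, and their estimator specifies both the feedback and the distribution of the effect. We use linearity in $A$ to dispense with all of these. The static model with $\rho\equiv1$ and strictly exogenous regressors is identified by \citet{canay2011}, through the deconvolution argument of \citet{kotlarski1967}, and by \citet{ponomareva2011}, who recovers the distribution from its moments and also treats quantile-varying effects with continuous covariates. \citet{rosen2012} derives bounds from a single quantile restriction.

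Little is known about nonlinear models with unrestricted feedback. \citet{chamberlain2022} treats conditional means with a multiplicative effect and shows that identification can fail with individual slopes. \citet{bdg2023} show that it fails in binary choice. \citet{bdg2025} characterize the moment conditions that are robust to feedback and heterogeneity, and establish identification in a Weibull duration model. Our moment conditions are robust in their sense; the new point is that they determine a nonparametric outcome distribution. Unbiased polynomial corrections and moment recursions are familiar from measurement-error models \citep{stefanski1989,hnip1991}, and our passage from estimated moments to a distribution follows \citet{kv2017}.

Section \ref{sec:model} sets up the model and the proxies. Section \ref{sec:id} contains the identification results. Section \ref{sec:est} defines the estimator, Section \ref{sec:limit} gives its limit theory, and Section \ref{sec:conc} concludes. The Appendix contains the proofs.

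\section{Quantile restrictions and proxies for the individual effect}
\label{sec:model}

\subsection{Notation and assumptions}

Write $\theta=(c,\beta',\rho)'$, $W_t=(X_t',A)'$, and $\Delta X_{t+1}=X_{t+1}-X_t$. For $w=(x',a)'$ let
\[
q_w(\tau)=c(\tau)+x'\beta(\tau)+\rho(\tau)a .
\]
Integrals without limits are over $\tau\in(0,1)$.

\begin{assumption}[Sequential quantile exogeneity]
\label{as:model}
With probability one, \eqref{eq:model} holds for all $\tau$ and $t$. Moreover $\int c=0$, $\int\rho=1$, and $r_k:=\int\rho^k\neq0$ for every $k$.
\end{assumption}

The first two integrals fix the location and scale of $A$. The condition on $r_k$ holds if $\rho\geq0$, that is, if a larger effect never lowers a quantile.

\begin{assumption}[Tails]
\label{as:tails}
For some $\epsilon>0$, $\int e^{\epsilon|\theta|}<\infty$ and $\E e^{\epsilon|A|}<\infty$. Each $X_t$ has finite moments of all orders.
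\end{assumption}

A \emph{structure} is a pair $S=(\theta,\Pp)$ satisfying Assumptions \ref{as:model} and \ref{as:tails}, where $\Pp$ is the law of $(H_T,Y_T,A)$. Two structures are \emph{observationally equivalent} if they give $(H_T,Y_T)$ the same law. The next two assumptions are imposed only on the true structure, not on its competitors.

\begin{assumption}[Support]
\label{as:support}
$\Var(W_1)$ is nonsingular, and every polynomial that vanishes almost surely at $W_1$ vanishes almost surely at each $W_t$.
\end{assumption}

This holds whenever $W_1$ has a density. The second part also holds if the law of each $W_t$ is dominated by that of $W_1$, so discrete regressors and finitely many types are allowed.

\begin{assumption}[Arellano--Bond rank]
\label{as:rank}
There is no $b\neq0$ such that $\E[b'\Delta X_{t+1}\mid H_t]=0$ almost surely for all $t<T$.
\end{assumption}

In words, no linear combination of the regressors is a martingale. A martingale with constant second moment does not move. Hence, if $\E[X_TX_T']=\E[X_1X_1']$, the assumption asks only that no linear combination of the regressors be constant over time.

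\subsection{Polynomial proxies}

Model \eqref{eq:model} implies
\begin{equation}
\E[Y_t^k\mid H_t,A]=m_k(W_t),\qquad
m_k(x,a)=\int q_w^k=\sum_{l=0}^k m_{kl}(x)\,a^l .
\label{eq:mk}
\end{equation}
Here $m_k$ is a polynomial of total degree $k$, and its coefficient on $a^k$ is $m_{kk}=r_k\neq0$. The system is triangular and can be inverted. Define $\psi_0=1$ and
\begin{equation}
\psi_j(y,x)=\frac1{r_j}\Big\{y^j-\sum_{l<j}m_{jl}(x)\psi_l(y,x)\Big\}.
\label{eq:psi}
\end{equation}
The polynomial $\psi_j$ has total degree $j$ and depends on the structure only through $m_1,\ldots,m_j$. For instance, $\psi_1(Y_t,X_t)$ is the mean residual $R_t=Y_t-X_t'\bar\beta$.

\begin{lemma}[Proxies multiply under feedback]
\label{lem:proxy}
For any $s\leq T$ and nonnegative integers $j_s,\ldots,j_T$,
\begin{equation}
\E\Big[\prod_{t=s}^T\psi_{j_t}(Y_t,X_t)\Bigm| H_s,A\Big]=A^{j_s+\cdots+j_T}.
\label{eq:product}
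\end{equation}
The identity uses \eqref{eq:mk} only for $k\leq\max_tj_t$.
\end{lemma}

The outcomes need not be independent given $A$ and the regressor path. The lemma holds because the conditional mean of each factor is free of $X_t$, so it does not matter how $X_t$ was chosen.

\section{Identification under unrestricted feedback}
\label{sec:id}

\subsection{From the mean slope to the quantile process}

\begin{theorem}[Four-period point identification]
\label{thm:main}
Let $T\geq4$, let $S=(\theta,\Pp)$ satisfy Assumption \ref{as:support}, and let $\wt S=(\wt\theta,\wt\Pp)$ be an observationally equivalent structure.
\begin{enumerate}[label=(\roman*)]
\item If $\int\wt\beta=\int\beta$, then $\wt\theta(\tau)=\theta(\tau)$ for every $\tau\in(0,1)$, and $\wt\Pp=\Pp$.
\item If $S$ satisfies Assumption \ref{as:rank}, then $\int\wt\beta=\int\beta$, and hence $\wt S=S$.
\end{enumerate}
\end{theorem}

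Since $\Pp$ is identified, so are the law of $A$ given the initial condition and the feedback process of each type. These are the inputs needed for dynamic counterfactuals.

The first round of the proof shows where the number four comes from. If $A$ were observed, we would find $m_2$ by regressing $Y_1^2$ on a quadratic in $(X_1,A)$. The highest powers of $A$ in the normal equations occur in
\[
\E[A^4]=\E[R_1R_2R_3R_4]\qquad\text{and}\qquad \E[Y_1^2A^2]=\E[Y_1^2R_2R_3].
\]
The other entries are obtained in the same way, so the regression can be computed from the data. This gives $\psi_2$, and with it $m_3$ and $m_4$, then $m_5,\ldots,m_8$, and so on. Each round is a least-squares projection, whose fitted value is always unique. This is why no completeness condition appears.

\begin{example}[Panel quantile autoregression]
Take $X_t=Y_{t-1}$, so that persistence $\beta(\tau)$ varies with the rank of the shock as in \citet{kx2006}. Suppose that Assumptions \ref{as:model} and \ref{as:tails} hold, $(Y_0,A)$ has a density, and $(Y_0,\ldots,Y_3)$ is not a martingale. Then the law of $(Y_0,\ldots,Y_4)$ identifies $c$, $\beta$, $\rho$, and the law of $(Y_0,A)$. The process need not be stationary.
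\end{example}

\begin{remark}[Time effects and controls]
Additive time effects, and controls whose coefficients do not vary with $\tau$, are identified together with $\bar\beta$ if Assumption \ref{as:rank} holds for the enlarged regressor vector. They can then be subtracted from $Y_t$. Assumption \ref{as:support} is needed only for the remaining regressors.
\end{remark}

\begin{remark}[Serial dependence]
Because past outcomes are in the conditioning set, \eqref{eq:model} makes the rank shocks serially independent. It is therefore not nested with the models of \citet{kt2026a,kt2026b}, which allow arbitrary serial dependence. The ranks here have a time-invariant distribution but the residuals $Y_t-q_{W_t}(\tau)$ do not, so there is no conflict with the incompatibility theorem of \citet{kt2026a}.
\end{remark}

\subsection{The rank condition and the number of periods}

\begin{proposition}[Failures of identification]
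\label{prop:fail}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For every $T\geq2$ there are two observationally equivalent structures with slopes $\beta\equiv1$ and $\wt\beta\equiv-1$, both satisfying Assumption \ref{as:support} and $\Var(\Delta X_{t+1})>0$ for all $t<T$.
\item For $T=2$ there are two observationally equivalent structures with $\theta\neq\wt\theta$, both satisfying Assumptions \ref{as:support} and \ref{as:rank}.
\end{enumerate}
\end{proposition}

\begin{proposition}[Shorter panels]
\label{prop:short}
Let $S$ satisfy Assumptions \ref{as:support} and \ref{as:rank}, and let $\wt S$ be observationally equivalent to it. Then $\wt S=S$ in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $T=3$, and every polynomial $\delta$ of degree at most two with $\E[\delta(W_t)\mid H_t]=0$ for $t=1,2$ vanishes almost surely at $W_1$.
\item $T\geq2$ and $\rho\equiv\wt\rho\equiv1$.
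\end{enumerate}
\end{proposition}

The condition in (i) concerns the rank of one finite matrix. That matrix is observable, since $A$ and $A^2$ can be replaced by $R_t$ and $R_tR_{t+1}$. We do not know whether the condition can be dropped. Part (ii) is the easy additive case, which in essence combines the Arellano--Bond and Kotlarski arguments.

\subsection{Richer heterogeneity and nonparametric regressor effects}

The passage from the mean to the quantiles also works in three larger models.

\begin{enumerate}[label=(M\arabic*),leftmargin=3em]
\item \emph{Interactive effects.} Let $A\in\R^d$, and replace $A$ by $f_t'A$ on the right of \eqref{eq:model} and in $W_t$. Any $d$ of the vectors $f_1,\ldots,f_T$ are linearly independent. Individual trends correspond to $f_t=(1,t)'$. Assumptions \ref{as:model} and \ref{as:tails} are maintained, without the normalization $\int c=0$.

\item \emph{Evolving heterogeneity.} Replace $A$ by $A_t$ on the right of \eqref{eq:model} and in $W_t$, and condition on $(H_t,A_1,\ldots,A_t)$. Let
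\[
Q_\tau(A_{t+1}\mid H_t,Y_t,A_1,\ldots,A_t)=c_A(\tau)+\rho_A(\tau)A_t,
\]
with $\int\rho_A^k\neq0$ for all $k$. Assumptions \ref{as:model} and \ref{as:tails} are maintained, the latter for $(\theta,c_A,\rho_A)$ and $A_1$. The support of $A_1$ is infinite.

\item \emph{Nonparametric regressor effects.} Replace the right of \eqref{eq:model} by $g_0(\tau,X_t)+g_1(\tau,X_t)A$. The functions $g_0$ and $g_1\geq0$ are bounded and measurable, $\inf_x\int g_1(\tau,x)\,d\tau>0$, and $A$ has an exponential moment.
\end{enumerate}

In each model $m_k(W_t)$ continues to denote the $k$th conditional moment of $Y_t$.

\begin{theorem}[The mean identifies the quantiles]
\label{thm:ext}
Consider two observationally equivalent structures of one of these models that have the same conditional mean function $m_1$.
\begin{enumerate}[label=(\roman*)]
\item In (M1), if $T\geq d+3$, the structures share $f_1,\ldots,f_T$, and one satisfies Assumption \ref{as:support}, then they have the same $\theta$.
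\item In (M2), if $T\geq5$ and one structure satisfies Assumption \ref{as:support}, then they have the same $(\theta,c_A,\rho_A)$.
\item In (M3), if $T\geq4$ and under one structure the law of $W_1$ dominates that of each $W_t$, then they have the same $\Pp$, and hence the same conditional quantiles.
\end{enumerate}
\end{theorem}

\begin{remark}[Identifying the mean]
The mean parameters in (M1) and (M2) are the subject of the quasi-differencing methods of \citet{hnr1988}, \citet{als2013}, and \citet{bb2000}. In (M3), suppose that $\int g_1(\tau,x)\,d\tau=1$ for all $x$, and normalize $\E\int g_0(\tau,X_1)\,d\tau=0$. The difference $\varphi(x)$ between two candidate means satisfies $\E[\varphi(X_2)\mid X_1]=\varphi(X_1)$. If $X_1$ and $X_2$ have the same law, this gives $\E\{\varphi(X_2)-\varphi(X_1)\}^2=0$. The mean is then identified unless some nonconstant function of the regressors is time invariant.
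\end{remark}

\section{Recursive least-squares estimation}
\label{sec:est}

We return to model \eqref{eq:model} and use the first four periods.

\begin{assumption}[Sampling and instruments]
\label{as:est}
The data are $n$ independent draws from a structure. The instruments $Z_t\in\R^p$ are known functions of $H_t$ with finite moments of all orders, and $\Gamma=\sum_{t\leq3}\E[Z_t\Delta X_{t+1}']$ is nonsingular. No nonzero polynomial vanishes almost surely at $W_1$.
\end{assumption}

Let $v_k(w)$ list the monomials in $w$ of degree at most $k$. Then $m_k=v_k'\gamma_k$, where
\[
\gamma_k=G_k^{-1}b_k,\qquad G_k=\E[v_k(W_1)v_k(W_1)'],\qquad b_k=\E[v_k(W_1)Y_1^k].
\]
The function $q_w$ is nondecreasing for every $w$ in the closed convex hull $\mathcal W$ of the support of $W_1$. The mean $w_0=\E W_1$ is interior to $\mathcal W$. Fix $\eta>0$ such that the ball of radius $2\eta$ about $w_0$ lies in $\mathcal W$. Let $u_1,\ldots,u_{p+1}$ be the coordinate vectors, and let $\E_n$ denote a sample mean. The estimator based on $K$ moments has four steps.

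\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=5em]
\item Compute $\wh{\bar\beta}=(\sum_{t\leq3}\E_nZ_t\Delta X_{t+1}')^{-1}\sum_{t\leq3}\E_nZ_t\Delta Y_{t+1}$, and set $\wh m_1(x,a)=x'\wh{\bar\beta}+a$.

\item For $k=2,\ldots,K$, form $\wh\psi_j$ for $j\leq\lceil k/2\rceil$ from \eqref{eq:psi}. In each entry of $G_k$, replace $A^j$ by $\prod_{t=1}^4\wh\psi_{j_t}(Y_t,X_t)$, splitting $j=\sum_tj_t$ as evenly as possible. Do the same in $b_k$ with periods $2,3,4$. Take sample means, and set $\wh\gamma_k=\wh G_k^{-1}\wh b_k$ and $\wh m_k=v_k'\wh\gamma_k$.

\item Let $\wh w_0=\E_n(X_1',Y_1-X_1'\wh{\bar\beta})'$ and $\wh w_l=\wh w_0+\eta u_l$. For $l=0,\ldots,p+1$, fit a quantile function $\wh q_l$ to the moments $\wh m_1(\wh w_l),\ldots,\wh m_K(\wh w_l)$, as specified in Section \ref{sec:limit}.

\item Define $\wh\theta(\tau)$ by the $p+2$ linear equations $(1,\wh w_l')\wh\theta(\tau)=\wh q_l(\tau)$.
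\end{enumerate}
If a step is undefined in the sample at hand, the estimator is set to zero.

\section{Limit theory and inference}
\label{sec:limit}

\subsection{Root-$n$ inference}

Let $\Psi$ be a known continuous, strictly increasing function on $(0,1)$ with $\int e^{\epsilon|\Psi|}<\infty$ for some $\epsilon>0$. Examples are the identity and the normal quantile function. Partition $(0,1)$ into $J-1\geq1$ intervals. Let $\mathcal S$ be the $J$-dimensional space of continuous functions that are affine in $\Psi$ on each interval. Piecewise-linear coefficients of this kind are used by \citet{abon2016}. In the \emph{spline version} of the estimator, $K=J$ and $\wh q_l$ is the nondecreasing element of $\mathcal S$ that solves $\int\wh q_l^{\,k}=\wh m_k(\wh w_l)$ for $k=1,\ldots,J$.

\begin{theorem}[Asymptotic normality with fixed $T$]
\label{thm:rootn}
Let Assumption \ref{as:est} hold.
\begin{enumerate}[label=(\roman*)]
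\item For fixed $K$, the vectors $\sqrt n(\wh\gamma_k-\gamma_k)$, $2\leq k\leq K$, converge jointly to a centered normal law.
\item Suppose that the coordinates of $\theta$ belong to $\mathcal S$ and that $q_{w_0}$ is strictly increasing. With probability tending to one, the equations defining the spline version have a unique solution. Moreover, $\sqrt n(\wh\theta-\theta)$ converges to a centered normal law on $\mathcal S^{p+2}$.
\end{enumerate}
In both parts, resampling individuals consistently estimates the limit law.
\end{theorem}

Part (i) needs no parametric form. The coefficients of $m_k$ include all order-$k$ moments of the slope process. In particular, the dispersion $\int(\beta-\bar\beta)(\beta-\bar\beta)'$ is $\sqrt n$-estimable after a single round of Step 2. It is zero exactly when the slopes do not vary across quantiles.

\subsection{Nonparametric rate}

Let $\mathcal P(M,\kappa)$ be the set of structures satisfying Assumption \ref{as:est} and the following conditions:
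\begin{enumerate}[label=(\alph*)]
\item $\rho\geq0$, and all coordinates of $A$, $X_t$, $Z_t$, and $\theta(\tau)$ are bounded by $M$ in absolute value;
\item the smallest singular value of $\Gamma$ is at least $\kappa$;
\item the law of $W_1$ is at least $\kappa$ times Lebesgue measure on some cube of side $\kappa$.
\end{enumerate}
No smoothness is imposed. Put $\bar y=M+(p+1)M^2$. In the \emph{nonparametric version} of the estimator, $\wh q_l$ is the quantile function of a distribution $F$ on the grid $\{j\bar y/n:|j|\leq n\}$ that minimizes $\max_{k\leq K}|\int y^k\,dF(y)-\wh m_k(\wh w_l)|$. This is a linear program.

\begin{theorem}[Minimax rate up to an iterated logarithm]
\label{thm:rate}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item There are positive constants $c_0,\eta,C$, depending only on $(p,M,\kappa)$, such that with $K=\lfloor c_0\log n/\log\log n\rfloor$ and for all large $n$,
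\[
\sup_{\mathcal P(M,\kappa)}\Pp\Big\{\int|\wh\theta-\theta|>C\,\frac{\log\log n}{\log n}\Big\}\leq\frac1n .
\]
\item Let $p=1$, $Z_t=X_t$, $M\geq3$, and $\kappa\leq1/16$. For every fixed $T\geq4$ there is $c_1>0$ such that for all large $n$,
\[
\inf_{\check\beta}\ \sup_{\mathcal P(M,\kappa)}\Pp\Big\{\int|\check\beta-\beta|\geq\frac{c_1}{\log n}\Big\}\geq\frac14,
\]
where the infimum is over all estimators.
\end{enumerate}
\end{theorem}

The lower bound uses only structures with strictly exogenous regressors and $\rho\equiv1$. Feedback and an unknown loading therefore cost at most a factor $\log\log n$ in the worst-case rate. The bound also shows that uniform root-$n$ estimation of the coefficient functions requires some further restriction, such as the one in Theorem \ref{thm:rootn}(ii).

\section{Conclusion}
\label{sec:conc}

With four periods, the linear quantile model with an individual effect is identified whenever its mean slope is. Lagged outcomes, heterogeneous feedback, and a quantile-dependent loading are all permitted, and the distribution of the effect and the feedback process are recovered as well.

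The result relies on an outcome equation that is affine in the effect, holds at all quantiles, and has thin tails. It does not cover a separate, unrestricted effect at each quantile. We have not studied finite-sample performance, and high-order moments are likely to be noisy in practice. Two theoretical questions remain open: whether three periods always suffice, and whether the factor $\log\log n$ in Theorem \ref{thm:rate} can be removed.

\appendix

\section{Proofs}

Under Assumption \ref{as:tails}, every polynomial in $(H_T,Y_T,A)$ is integrable. We use the classical fact that a law on $\R$ with an exponential moment is determined by its moments.

\subsection{Proof of Lemma \ref{lem:proxy} and Theorem \ref{thm:main}}

\begin{proof}[Proof of Lemma \ref{lem:proxy}]
By \eqref{eq:mk}, \eqref{eq:psi}, and induction on $j$,
\[
\E[\psi_j(Y_t,X_t)\mid H_t,A]=r_j^{-1}\Big\{m_j(W_t)-\sum_{l<j}m_{jl}(X_t)A^l\Big\}=A^j .
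\]
The factors in \eqref{eq:product} dated before $T$ are functions of $H_T$. Conditioning on $(H_T,A)$ therefore replaces the last factor by $A^{j_T}$. Repeat for $t=T-1,\ldots,s$.
\end{proof}

Fix observationally equivalent structures $S$ and $\wt S$, with $S$ satisfying Assumption \ref{as:support}. Call a conditional expectation given observed variables \emph{common} if it is almost surely the same function of those variables under $\Pp$ and $\wt\Pp$. Let $I(K)$ be the statement
\[
m_k(W_t)=\wt m_k(W_t)\quad\Pp\text{-almost surely, for all }k\leq K\text{ and }t\leq T .
\]
Under $I(K)$, the equation $\E[Y_t^k\mid H_t,A]=\wt m_k(W_t)$ holds for $k\leq K$ under both laws. Hence \eqref{eq:product} holds under both laws for the same polynomials $\wt\psi_0,\ldots,\wt\psi_K$. Their products are functions of the observed data. Therefore $I(K)$ implies that
\begin{equation}
\E[A^j\mid H_s]\ \text{ is common for }\ j\leq K(T-s+1).
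\label{eq:common}
\end{equation}

\begin{lemma}[Least-squares step]
\label{lem:step}
Suppose that $\E[A^j\mid X_1,Y_1]$ is common for $j\leq k$ and that $\E[A^j\mid X_1]$ is common for $j\leq2k$. Then $m_k(W_t)=\wt m_k(W_t)$ $\Pp$-almost surely for every $t$.
\end{lemma}

\begin{proof}
Let $\delta=m_k-\wt m_k$ and consider
\[
\xi=\delta(W_1)\{Y_1^k-\wt m_k(W_1)\}.
\]
This is a finite sum of terms $\varphi(X_1)Y_1^kA^j$ with $j\leq k$ and terms $\varphi(X_1)A^j$ with $j\leq2k$. By hypothesis it has the same expectation under both laws. Now condition on $W_1$ and use \eqref{eq:mk}. Under $\wt\Pp$ the expectation is zero, and under $\Pp$ it is $\E[\delta(W_1)^2]$. Thus $\delta(W_1)=0$ $\Pp$-almost surely, and Assumption \ref{as:support} extends this to every $W_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Since $m_1(x,a)=x'\bar\beta+a$, the hypothesis gives $I(1)$. Suppose that $I(K)$ holds. Apply \eqref{eq:common} with $s=2$ and $s=1$, noting that $(X_1,Y_1)$ is part of $H_2$:
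\begin{equation}
\E[A^j\mid X_1,Y_1]\text{ is common for }j\leq3K,\qquad
\E[A^j\mid X_1]\text{ is common for }j\leq4K .
\label{eq:34}
\end{equation}
Lemma \ref{lem:step} then applies to every $k\leq2K$ and gives $I(2K)$. Hence $I(K)$ holds for all $K$.

By \eqref{eq:common} with $s=T$, all moments of $A$ given $H_T$ are common. The conditional law of $A$ has an exponential moment almost surely, so $(H_T,A)$ has the same law under both structures. In particular, so does each $W_t$.

For almost every value $w$ of $W_t$, both $q_w$ and $\wt q_w$ are quantile functions. The corresponding laws have exponential moments, and $m_k(w)=\wt m_k(w)$ for all $k$. Hence $q_w(\tau)=\wt q_w(\tau)$ for all $\tau$. With $t=T$, this shows that the law of $Y_T$ given $(H_T,A)$ is the same, so $\wt\Pp=\Pp$. With $t=1$, it gives $(1,W_1')\{\theta(\tau)-\wt\theta(\tau)\}=0$ almost surely. Nonsingularity of $\Var(W_1)$ yields $\wt\theta(\tau)=\theta(\tau)$.

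(ii) Under either structure, $\E[\Delta Y_{t+1}-\Delta X_{t+1}'\bar\beta\mid H_t]=0$ with that structure's mean slope. Subtracting, $b=\int(\beta-\wt\beta)$ satisfies $\E[b'\Delta X_{t+1}\mid H_t]=0$ for all $t<T$. So $b=0$. This argument is valid for any $T\geq2$.
\end{proof}

\subsection{Proofs for the rank condition and shorter panels}

\begin{proof}[Proof of Proposition \ref{prop:fail}]
(i) For $s\in\{-1,1\}$, let $X_1\sim N(0,1)$ and $A\mid X_1\sim N(sX_1,1)$. With independent standard normal shocks $\varepsilon_t,\xi_t$, set
\[
Y_t=-sX_t+A+\varepsilon_t,\qquad
X_{t+1}=X_t+\tfrac12\{s(A-a_t)+\sigma_t\xi_t\},
\]
where $a_t$ and $\sigma_t^2$ are the mean and variance of $A$ given $(H_t,Y_t)$. This is a structure with slope $-s$, and $W_1$ has a density.

We claim that the law of $A-sX_t$ given $H_t$ is a nondegenerate normal law that does not depend on $s$. This is true at $t=1$. If it is true at $t$, then the law of $Y_t$ given $H_t$ does not depend on $s$. Neither does the updated law $N(a_t-sX_t,\sigma_t^2)$ of $A-sX_t$, and $\sigma_t>0$. Given $(H_t,Y_t)$, the variables
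\[
\Delta X_{t+1}\qquad\text{and}\qquad A-sX_{t+1}=a_t-sX_t+\tfrac12\{A-a_t-s\sigma_t\xi_t\}
\]
are jointly normal and uncorrelated. Their means are $0$ and $a_t-sX_t$, and each has variance $\sigma_t^2/2$. This proves the claim at $t+1$. It also shows that every conditional law of the observed sequence is free of $s$.

(ii) Let $Y_t=X_t+R_t$, where $X_1,X_2$ are independent standard normal variables, independent of everything else. Given a type $\xi$, let $R_1,R_2$ be independent with density $1+\xi(2r-1)/3$ on $[0,1]$. In the first structure, $\xi=\pm1$ with equal probability. In the second, $\xi=2$ with probability $1/5$ and $\xi=-1/2$ otherwise. Both have $\E\xi=0$ and $\E\xi^2=1$, so $(R_1,R_2)$ has the same density in both.

Put $A=\E[R_t\mid\xi]=1/2+\xi/18$. In each structure $A$ takes two values, so the conditional quantile of $R_t$ can be written as $c(\tau)+\rho(\tau)A$. Integrating gives $\int c=0$ and $\int\rho=1$, and stochastic dominance gives $\rho\geq0$. Assumptions \ref{as:model}--\ref{as:rank} hold.

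The conditional median of $R_t$ is $1/2+u$, where $u=\xi(1/4-u^2)/3$, and $u$ is odd in $\xi$. If the structures shared $(c,\rho)$, we would have $u=\lambda\xi$ at all four values of $\xi$ for some $\lambda$. Then $3\lambda=1/4-\lambda^2\xi^2$ would hold for both $\xi=1$ and $\xi=2$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Assumption \ref{as:rank} gives $I(1)$. It suffices to prove $I(K)$ for all $K$, since the rest of the proof of Theorem \ref{thm:main} does not use $T\geq4$.

(i) Let $\delta=m_2-\wt m_2$. For $t=1,2$ we have $\E[\delta(W_t)\mid H_t]=\E[Y_t^2-\wt m_2(W_t)\mid H_t]$. The right-hand side is common by \eqref{eq:common}, and it is zero under $\wt\Pp$. The hypothesis and Assumption \ref{as:support} give $I(2)$. For $K\geq2$ we have $K+1\leq2K$ and $2(K+1)\leq3K$. So \eqref{eq:common} and Lemma \ref{lem:step} show that $I(K)$ implies $I(K+1)$.

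(ii) Now $m_k(x,a)=\sum_j\binom kj\mu_j(x)a^{k-j}$, where $\mu_j(x)=\int(c+x'\beta)^j$. Under $I(K)$, induction on $j$ gives $\mu_j(X_1)=\wt\mu_j(X_1)$ for $j\leq K$. Hence $(m_{K+1}-\wt m_{K+1})(W_1)$ is a function of $X_1$ alone, and so it equals $\E[Y_1^{K+1}-\wt m_{K+1}(W_1)\mid X_1]$. This is common by \eqref{eq:common}, because $K+1\leq2K$, and it is zero under $\wt\Pp$. Assumption \ref{as:support} gives $I(K+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ext}}

In parts (i) and (ii), Lemma \ref{lem:step} holds as stated with $f_1'A$ or $A_1$ in place of $A$. We show that $I(K)$ implies \eqref{eq:34} for this variable. It follows that $I(K)$ holds for all $K$, and then \eqref{eq:34} shows that $W_1$ has the same law under both structures. The last paragraph of the proof of Theorem \ref{thm:main}(i), with $t=1$, gives $\wt\theta=\theta$.

\begin{proof}[Proof of (i)]
We use an elementary spanning property known from box-spline theory; see \citet{hr2011}. For any set of $N\geq d$ periods, the products $\prod_t(f_t'a)^{j_t}$ with all $j_t\leq K$ span every polynomial in $a$ of degree at most $K(N-d+1)$. To see this, take such a product of degree less than $K(N-d+1)$. At most $N-d$ of its exponents equal $K$, so at least $d$ are smaller. The corresponding forms $f_t'a$ span all linear forms. Multiplying the product by any linear form therefore gives a combination of admissible products of the next degree. Induction on the degree proves the property.

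Under $I(K)$, the proof of Lemma \ref{lem:proxy} shows that $\prod_{t\geq s}\wt\psi_{j_t}(Y_t,X_t)$ has mean $\prod_{t\geq s}(f_t'A)^{j_t}$ given $(H_s,A)$, under both laws. Apply the spanning property to $(f_1'a)^j$, first with the $T-1\geq d+2$ periods after the first, and then with all $T\geq d+3$ periods. This gives \eqref{eq:34}.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\ell_k(a)=\int(c_A+\rho_Aa)^k$, a polynomial of degree exactly $k$. Write $C(t,D)$ for the statement that $\E[A_t^j\mid H_t]$ is common for $j\leq D$. Assume $I(K)$. The single-period proxies give $C(t,K)$ for every $t$. We need two implications.

\emph{(a) $C(2,D)$ and $C(3,D)$ imply $\ell_k=\wt\ell_k$ for $k\leq D$.}
Let $\delta=\ell_k-\wt\ell_k$. Then $\E[\delta(A_2)\mid H_2]=\E[A_3^k-\wt\ell_k(A_2)\mid H_2]$. The right-hand side is common and vanishes under $\wt\Pp$. It follows that $\E[\delta^*(A_1)\mid X_1,Y_1]=0$, where $\delta^*(a)=\int\delta(c_A+\rho_Aa)$. Some linear combination $\psi$ of the proxies of $S$ satisfies $\E[\psi(Y_1,X_1)\mid X_1,A_1]=\delta^*(A_1)$ under $\Pp$. Hence
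\[
\E[\delta^*(A_1)^2]=\E[\delta^*(A_1)\psi(Y_1,X_1)]=0 .
\]
As $A_1$ has infinite support, $\delta^*=0$. The map $\delta\mapsto\delta^*$ preserves degrees, so $\delta=0$.

\emph{(b) If $C(t+1,D)$ holds and $\ell_k=\wt\ell_k$ for $k\leq D$, then $\E[A_t^j\mid H_t,Y_t]$ is common for $j\leq D$, and $C(t,D+K)$ holds.}
Indeed, $\E[\ell_k(A_t)\mid H_t,Y_t]=\E[A_{t+1}^k\mid H_t,Y_t]$ is common, and $\ell_0,\ldots,\ell_D$ span the polynomials of degree at most $D$. For the second claim, $\E[A_t^{i+j}\mid H_t]=\E[\wt\psi_i(Y_t,X_t)A_t^j\mid H_t]$ under both laws when $i\leq K$.

Applying (a) and then (b) with $D=K$ gives $C(t,2K)$ for $t\leq4$. With $D=2K$ they give $C(t,3K)$ for $t\leq3$. With $D=3K$ and $t=1$ they give \eqref{eq:34}.

Finally, once $I(K)$ holds for all $K$, (a) gives $\ell_k=\wt\ell_k$ for all $k$. So the quantile functions $c_A+\rho_Aa$ and $\wt c_A+\wt\rho_Aa$ agree at almost every value $a$ of $A_1$. Two such values determine $(c_A,\rho_A)$.
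\end{proof}

\begin{proof}[Proof of (iii)]
Now $m_k(x,a)$ is a polynomial of degree $k$ in $a$ whose coefficients are bounded functions of $x$. Its leading coefficient $r_k(x)=\int g_1^k\geq(\int g_1)^k$ is bounded away from zero. Thus \eqref{eq:psi}, with $r_j(x)$ in place of $r_j$, defines polynomials in $y$ with bounded coefficients. Lemmas \ref{lem:proxy} and \ref{lem:step} hold with the same proofs, with domination replacing Assumption \ref{as:support}. The proof of Theorem \ref{thm:main}(i) then gives $\wt\Pp=\Pp$.
\end{proof}

\subsection{Asymptotic theory}

\begin{proof}[Proof of Theorem \ref{thm:rootn}]
(i) An entry of $G_k$ involves $A^j$ with $j\leq2k$, and an entry of $b_k$ involves $A^j$ with $j\leq k$. The even splits in Step 2 therefore have $j_t\leq\lceil k/2\rceil<k$. By induction, $\wh\gamma_k$ is a rational function of a fixed finite vector of sample means of monomials in the data and instruments. By Lemma \ref{lem:proxy}, its value at the population means is $\gamma_k$. The denominators there are products of $\det\Gamma$, the $r_j$, and the $\det G_j$, all nonzero. The central limit theorem and the delta method give the result.

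(ii) Define $\Phi:\mathcal S\to\R^J$ by $\Phi(q)=(\int q^k)_{k=1}^J$, and let $q\in\mathcal S$ be strictly increasing. We use a sign-change argument of the kind in \citet{ks1966}. A nonzero $h\in\mathcal S$ is monotone on each of $J-1$ intervals, so it changes sign at most $J-1$ times. Choose zeros $s_1<\cdots<s_r$ of $h$, with $r\leq J-1$, and a sign such that $\pm h(\tau)\prod_i(\tau-s_i)\geq0$. With the same sign, let
\[
\pi(y)=\pm\prod_{i=1}^r\{y-q(s_i)\}.
\]
Then $\int\pi(q)h>0$. Since $\pi$ has degree at most $J-1$, the directional derivative $(k\int q^{k-1}h)_{k=1}^J$ is nonzero. So the Jacobian of $\Phi$ at $q$ is nonsingular.

Suppose next that $h=q-\wt q\neq0$ with $\wt q\in\mathcal S$ nondecreasing. The two functions agree at each $s_i$. Hence no root of $\pi$ lies strictly between $\wt q(\tau)$ and $q(\tau)$, and $\int_{\wt q(\tau)}^{q(\tau)}\pi(y)\,dy>0$ whenever $h(\tau)\neq0$. Integrating over $\tau$ shows that $\Phi(\wt q)\neq\Phi(q)$.

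Let $w_l=w_0+\eta u_l$. The function $q_{w_l}$ is the average of $q_{w_0}$ and the nondecreasing function $q_{w_0+2\eta u_l}$, so it is strictly increasing. Strictly increasing functions form an open subset of $\mathcal S$. By the inverse function theorem, with probability tending to one the moment equations have a strictly increasing solution, which is a smooth function of $(\wh m_k(\wh w_l))_{k\leq J}$. By the previous paragraph it is the only nondecreasing solution. Thus $\wh\theta$ is a smooth function of finitely many sample means, with value $\theta$ at the population means. The delta method gives normality, and the delta method for the bootstrap gives the last claim in both parts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}(i)]
Let $\|\cdot\|$ be the sum of the absolute coefficients of a polynomial; this norm is submultiplicative. The letter $C$ denotes constants depending only on $(p,M,\kappa)$, and $B_k$ denotes quantities of the form $(k+1)^{Ck}$. Both may change from line to line. Put $\epsilon=n^{-1/3}$ and $e_k=\max_{j\leq k}\|\wh m_j-m_j\|$.

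\emph{Sampling error.} The number of monomials of degree $j\leq2K$ in the data and instruments is polylogarithmic in $n$. By Hoeffding's inequality and a union bound, with probability at least $1-1/n$ each has sample mean within $C^j\epsilon$ of its expectation. We work on this event. On it, $e_1\leq C\epsilon$ and $|\wh w_0-w_0|\leq C\epsilon$.

\emph{Size of the proxies.} Since $\rho\geq0$ and $\int\rho=1$, Jensen's inequality gives $1\leq r_l\leq r_j$ for $l\leq j$. With $D=(p+1)M$ we have $\|m_{jl}\|\leq\binom jlr_lD^{j-l}$. So \eqref{eq:psi} gives
\[
\frac{\|\psi_j\|}{j!}\leq1+\sum_{l<j}\frac{D^{j-l}}{(j-l)!}\frac{\|\psi_l\|}{l!}
\leq1+(e^D-1)\max_{l<j}\frac{\|\psi_l\|}{l!},
\]
and hence $\|\psi_j\|\leq j!\,e^{Dj}$.

Let $\mathcal M$ be the triangular matrix $(m_{jl})_{j,l\leq k}$. Give matrices of polynomials the submultiplicative norm equal to the largest row sum of $\|\cdot\|$. Row $j$ of $\mathcal M^{-1}$ lists the coefficients of $\psi_j$ in powers of $y$, so $\|\mathcal M^{-1}\|\leq B_k$. Also $\|\wh{\mathcal M}-\mathcal M\|=e_k$. If $e_k\|\mathcal M^{-1}\|\leq1/2$, the diagonal entries of $\wh{\mathcal M}$ are nonzero constants. The identity $\wh{\mathcal M}^{-1}-\mathcal M^{-1}=\wh{\mathcal M}^{-1}(\mathcal M-\wh{\mathcal M})\mathcal M^{-1}$ then yields
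\begin{equation}
\|\wh\psi_j\|\leq B_k,\qquad\|\wh\psi_j-\psi_j\|\leq B_ke_k,\qquad j\leq k .
\label{eq:perturb}
\end{equation}

\emph{Conditioning.} Expand a polynomial $g$ of degree at most $k$ in the orthonormal tensor Legendre basis of the cube in condition (c). There are at most $C^k$ basis elements involved, and each has coefficient norm at most $C^k$. Thus $\|g\|^2\leq C^k\E[g(W_1)^2]$, and the smallest eigenvalue of $G_k$ is at least $C^{-k}$. Also $\|m_k\|\leq C^k$.

\emph{The recursion.} An entry of $\wh G_k$ or $\wh b_k$ is the sample mean of a monomial times at most four estimated proxies of order at most $\lceil k/2\rceil$. The total degree is at most $2k$. By \eqref{eq:perturb}, replacing the estimated proxies by the true ones changes the entry by at most $B_ke_{\lceil k/2\rceil}$. Replacing the sample mean by the expectation changes it by at most $B_k\epsilon$. By Lemma \ref{lem:proxy}, the result is the population entry. Now use
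\[
\wh\gamma_k-\gamma_k=\wh G_k^{-1}\{\wh b_k-b_k-(\wh G_k-G_k)\gamma_k\}
\]
and the eigenvalue bound. For a sufficiently large constant $C_1$ and all $2\leq k\leq K$, we obtain
\begin{equation}
\epsilon+e_k\leq(k+1)^{C_1k}\,(\epsilon+e_{\lceil k/2\rceil})
\label{eq:recursion}
\end{equation}
whenever the right-hand side is at most one. This proviso also guarantees that the inverses exist.

The iterates of $k\mapsto\lceil k/2\rceil$ that exceed one, including $k$ itself, sum to at most $4k$. So \eqref{eq:recursion} gives $\epsilon+e_K\leq C(K+1)^{4C_1K}\epsilon$, provided this bound is at most one. For $c_0$ small enough and $n$ large, the bound is at most $n^{-1/6}$.

\emph{The evaluation points.} For a unit vector $u$, the variable $\xi=u'(W_1-w_0)$ has mean zero and is bounded by $C$. By condition (c) its variance is at least $1/C$. Hence $\E\max(\xi,0)=\E|\xi|/2$ is bounded below uniformly in $u$. So $\mathcal W$ contains a ball about $w_0$ of a radius $2\eta$ depending only on $(p,M,\kappa)$. For large $n$ every $\wh w_l$ lies in $\mathcal W$. Then $q_{\wh w_l}$ agrees almost everywhere with the quantile function of a law $F_l$ on $[-\bar y,\bar y]$ whose moments are $m_k(\wh w_l)$.

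\emph{From moments to quantiles.} Rounding $F_l$ to the grid changes its $k$th moment by at most $k\bar y^k/n$. Hence the first $K$ moments of the fitted law are within $C^Kn^{-1/6}$ of those of $F_l$. By Jackson's theorem, a $1$-Lipschitz function on $[-\bar y,\bar y]$ that vanishes at zero is uniformly within $C/K$ of a polynomial of degree $K$. This polynomial is bounded by $C$, so its coefficient norm is at most $C^K$ by the Legendre argument above. The $L^1$ distance between two quantile functions is the largest difference between the corresponding expectations of a $1$-Lipschitz function. Therefore
\[
\int|\wh q_l-q_{\wh w_l}|\leq C/K+C^Kn^{-1/6}\leq C/K,
\]
because $C^K=n^{o(1)}$. The linear system in Step 4 has a bounded inverse, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}(ii)]
We construct two structures whose errors lie on interlaced lattices, and we let a smooth individual effect hide the difference.

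\emph{Construction.} Let $N=\lceil2\log_2n\rceil$ and $h=1/\{N(T+1)\}$. Let $\chi$ be the $N$-fold convolution of the uniform density on $[-1/N,1/N]$. Let $g$ be the convolution of $\chi$ with the uniform density on $[-2,2]$, so that $g=1/4$ on $[-1,1]$. The derivative of each narrow uniform factor is a signed measure of total variation $N$. Hence $\chi$ and $g$ have continuous derivatives of each order $j\leq N-2$, bounded by $N^{j+1}$.

For $\alpha\in\{0,1/2\}$, let $\nu_\alpha$ put mass $h\chi(z)$ on each $z\in h(\Z+\alpha)$. These masses sum to one, because the width $2/N$ of a uniform factor is an integer multiple of $h$. Let $\beta_\alpha$ be the quantile function of $\nu_\alpha$. Then $|\beta_0(\tau)-\beta_{1/2}(\tau)|\geq h/2$ for every $\tau$.

With probability $1/2$, let the regressor path be constant at a uniform draw from $[1,3]$. Otherwise let it be $(1,3,\ldots,3)$. Independently, let $A$ have density $g$ and let $\zeta_1,\ldots,\zeta_T$ be independent with law $\nu_\alpha$. Set $Y_t=A+X_t\zeta_t$. This is a structure with $c=0$, $\rho=1$, and $\beta=\beta_\alpha$. It has $\Gamma=1$, and the law of $W_1$ is at least $1/16$ times Lebesgue measure on $[1,3]\times[-1,1]$. So it belongs to $\mathcal P(M,\kappa)$.

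\emph{Distance between the observed laws.} Fix a path $x$. Let $\Lambda=\prod_t(hx_t\Z)$ and $h_x=h\max_tx_t$. For both kinds of path, $h_x\1\in\Lambda$ and the error vector $(x_t\zeta_t)_t$ lies in $\Lambda+\alpha h_x\1$. For the nonconstant path this uses $3h\alpha-h\alpha\in h\Z$. Choose representatives $\lambda$ of $\Lambda$ modulo $h_x\Z\1$. The error vector is then uniquely $\lambda+h_x(j+\alpha)\1$ with $j\in\Z$. The outcome vector is $\lambda+z\1$, where $z=A+h_x(j+\alpha)$. The joint density of $(\lambda,z)$ is
\[
h^T\sum_{j\in\Z}F\{h_x(j+\alpha)\},\qquad
F(u)=g(z-u)\prod_{t=1}^T\chi\Big(\frac{\lambda_t+u}{x_t}\Big).
\]
The function $F$ does not depend on $\alpha$ and is supported in an interval of length six. With $r=N-2$, Leibniz's rule gives $|F^{(r)}|\leq N^{T+1}\{(T+1)N\}^r$. By Poisson summation and $r$ integrations by parts,
\[
\Big|h_x\sum_jF\{h_x(j+\alpha)\}-\int_\R F(u)\,du\Big|
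\leq6N^{T+1}\sum_{k\neq0}\Big\{\frac{(T+1)Nh_x}{2\pi|k|}\Big\}^r
\leq CN^{T+1}2^{-N},
\]
since $(T+1)Nh_x\leq3$. Here and below, $C$ depends only on $T$. As $h^T\leq h_x$, the two densities differ by at most $CN^{T+1}2^{-N}$.

At most $CN^T$ values of $\lambda$ carry mass, and for each of them $z$ ranges over an interval of length at most twelve. The total variation distance between the two observed laws is therefore at most $CN^{2T+1}2^{-N}=o(1/n)$. For large $n$, the distance between the laws of the two samples is at most $1/2$. By Le Cam's two-point inequality, under one of the structures any estimator has $L^1$ error at least $h/4$ with probability at least $1/4$. Since $h$ is of order $1/\log n$, the result follows.
\end{proof}

\end{document}
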